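\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Three-manifolds up to cyclic branched coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of H. Hilden and J. Montesinos, every closed oriented $3$-manifold is joined to $S^3$ by a chain of cyclic branched coverings of degrees $2$ and $3$, taken in either direction. We show that double coverings alone do not suffice, and that no other single prime does. For each prime $p$ we construct an invariant, the \textit{$p$-root}, which is only rescaled by a $p$-fold cyclic branched covering. It separates any two hyperbolic manifolds without symmetries of order $p$, so there are infinitely many equivalence classes even among homology spheres. On the other hand, we use surgery in the kernel of a dihedral coloring to show that the degree $2$, together with any one odd prime degree, joins every homology sphere to $S^3$.
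\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Every closed, connected, oriented $3$-manifold $M$ is a simple $3$-fold branched covering of $S^3$ \cite{Hi,Mo2}. This covering is irregular, but its Galois closure $Y$ carries an action of the dihedral group of order $6$. We therefore obtain a chain
$$M\longleftarrow Y\longrightarrow Y/\Z_3\longrightarrow S^3$$
of cyclic branched coverings, of degrees $2$, $3$ and $2$ (compare \cite{Mo3}).

Here a \textit{$p$-fold cyclic branched covering} is the quotient map $N\to N/\Z_p$ of a non-trivial orientation preserving action on a closed, connected, oriented $3$-manifold. The branch set may be empty. For a set $P$ of primes, call two manifolds \textit{$P$-equivalent} if they are joined by a finite chain of cyclic branched coverings with degrees in $P$, each pointing in either direction. If $P=\{p\}$ we say \textit{$p$-equivalent}. The chain above shows that there is only one $\{2,3\}$-equivalence class. Is the prime $3$ needed, or can every $3$-manifold be reached from $S^3$ by double branched coverings and quotients?

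Several special cases are classical. R. Fox showed that the $3$-torus is not a double branched covering of $S^3$ \cite{Fox}. Hilden and Montesinos asked in Kirby's list \cite{Ki} whether every homology sphere is one, and R. Myers showed that the answer is no \cite{My}. F. Raymond and J. Tollefson found manifolds with no periodic maps \cite{RT}, and D. Auckly gave hyperbolic homology spheres which double cover no manifold at all \cite{Au}. These results restrict the quotients of a given manifold. They give no information once we may first pass to a covering, because every manifold has many double branched coverings and these may have new symmetries. For instance, one of them is a surface bundle \cite{Sa}. We have not seen the general question stated in print, and we know of no earlier obstruction to $2$-equivalence. We answer it as follows.

\begin{thm}\label{thm:Main}\textit{\textbf{Main Theorem}}\\
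Let $p$ be a prime, and let $\mathcal{H}_p$ be the class of closed oriented hyperbolic $3$-manifolds with no orientation preserving isometry of order $p$.
\begin{enumerate}
\item No member of $\mathcal{H}_p$ is $p$-equivalent to $S^3$. Two members are $p$-equivalent only if there is an orientation preserving homeomorphism between them.
\item There are infinitely many $p$-equivalence classes of integral homology spheres.
\item There is an invariant $v_p\geq 0$ of closed, connected, oriented $3$-manifolds which equals the hyperbolic volume on $\mathcal{H}_p$, and satisfies $v_p(N)=p\,v_p(M)$ for every $p$-fold cyclic branched covering $N\to M$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:Primes}
If all closed, connected, oriented $3$-manifolds are $P$-equivalent, then $P$ contains $2$ and an odd prime.
\end{cor}

For homology spheres, the choice of the odd prime does not matter.

\begin{thm}\label{thm:Two}
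For every odd prime $q$, all integral homology spheres are $\{2,q\}$-equivalent.
\end{thm}

We do not know whether Theorem \ref{thm:Two} extends to all $3$-manifolds when $q\geq5$.

One might try to prove Theorem \ref{thm:Main} by showing that each class contains just one manifold with no symmetry of order $p$. The following example shows that this is false.

\begin{ex}\label{ex:Klein}
Let $A$ be a knot exterior and $\alpha$ a slope. The Dehn filling $A(\alpha)$ is $2$-equivalent to a union of $A$ with the twisted $I$-bundle over the Klein bottle.
\end{ex}

\begin{proof}
Write $\partial A=\R^2/\Z^2$ with $\alpha$ the $x$-direction, and consider the involutions
$$(x,y,t)\mapsto(-x,y,-t),\qquad (x,y,t)\mapsto(-x,y+\tfrac12,-t)$$
of $\partial A\times[-1,1]$. Each extends to an involution which exchanges two copies of $A$ attached at the ends. The two gluing maps are isotopic, so we have two involutions of one closed manifold. The quotients of $\partial A\times[-1,1]$ are a solid torus with meridian $\alpha$ and the twisted $I$-bundle.
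\end{proof}

If $A$ is hyperbolic with no symmetries and $\alpha$ is long, then neither of these manifolds has an involution. What the solid torus and the $I$-bundle have in common is that $\alpha$ is rationally null-homologous in both. Our invariant keeps exactly this much information about the non-hyperbolic part of a manifold.

The proof of the Main Theorem has three steps. First we enlarge the class of manifolds, so that a graph manifold can be replaced by the subspace which it determines in the homology of its boundary. Next we show that removing graph manifolds and filling in the slopes so determined leads to a unique hyperbolic \textit{core}, and that this process is compatible with finite group actions. Last, we divide the core by a Sylow $p$-subgroup of its symmetry group and repeat. The end result is the \textit{root}. The name, and the pattern of proving uniqueness by induction on a complexity, come from C. Hog-Angeloni and S. Matveev \cite{HM}. Sylow subgroups of isometry groups are a standard tool for cyclic branched coverings which are hyperbolic; see for example \cite{RZ}.

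Section \ref{sec:Weighted} introduces weighted manifolds, their restrictions and their quotients. The core and the root are constructed in Section \ref{sec:Invariants}. In Section \ref{sec:Proofs} we prove Theorem \ref{thm:Two}, and then deduce the Main Theorem and its corollary.

\section{Weighted manifolds}\label{sec:Weighted}

We work in the PL category, where finite group actions on $3$-manifolds can be smoothed \cite{La}. All homeomorphisms and actions preserve orientation. In Sections \ref{sec:Weighted} and \ref{sec:Invariants}, homology has rational coefficients.

\subsection{Preliminaries}

A compact oriented $3$-manifold $A$ is \textit{admissible} if its boundary consists of spheres and tori. It may be disconnected or empty. To \textit{split} $A$ is to cut it along finitely many disjoint spheres and then cap every boundary sphere with a ball. The splitting is \textit{complete} if all the resulting components are irreducible. Every splitting can be continued to a complete one. Apart from copies of $S^3$, two complete splittings are homeomorphic by a map which is the identity on the boundary tori. This is the Kneser--Milnor theorem, in the form given by its usual proof \cite{Hat}.

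The torus decomposition of a complete splitting is unique up to isotopy. By the theorem of Thurston and Perelman, its pieces are Seifert fibered or \textit{hyperbolic}, meaning that the interior has a complete hyperbolic metric of finite volume. Let $\vol(A)$ be the total volume of the hyperbolic pieces. We call $A$ a \textit{graph manifold} if $\vol(A)=0$. Up to a universal factor, $\vol$ is the simplicial volume, and it has the following properties \cite{Gr,So,Th}.

\begin{enumerate}
\item[(V1)] Gluing boundary components in pairs does not increase $\vol$.
\item[(V2)] If a finite group $G$ acts on $A$, and $A\to A/G$ has degree $d$ over a component $D$, then the preimage of $D$ has volume at least $d\vol(D)$.
\item[(V3)] Dehn filling one or more boundary tori of a hyperbolic manifold strictly decreases $\vol$.
\item[(V4)] The set of values of $\vol$ is well-ordered.
\end{enumerate}

Property (V3) holds even if the filled manifold is not hyperbolic. Indeed, giving the new cores a small cone angle $2\pi/n$ produces a hyperbolic orbifold of smaller volume \cite{NZ}, and we may apply (V2) to a finite regular manifold covering of this orbifold.

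We also need two facts about an action of a finite group on $A$.

\begin{enumerate}
\item[(E1)] The spheres of a complete splitting may be chosen invariant. The action extends over the caps by coning, and the union of the hyperbolic pieces may then be chosen invariant \cite{JR,MS}.
\item[(E2)] If every component of $A$ is hyperbolic, the action is conjugate to one which is isometric on the interior \cite[Theorem H]{DL}.
\end{enumerate}

\subsection{Definitions}

\begin{definition}
A \textit{weighted manifold} is a triple $\bA=(A,w,\Lambda)$. Here $A$ is admissible, $w$ is a locally constant function on $A$ with positive rational values, and $\Lambda\subset H_1(\partial A)$ is a subspace which is isotropic for the form
$$\omega(x,y)=\sum_{T}w(T)\,x_T\cdot y_T .$$
The sum is over the boundary tori, and $x_T$ is the component of $x$ in $H_1(T)$. An isomorphism is a homeomorphism preserving $w$ and $\Lambda$.
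\end{definition}

A closed manifold is regarded as a weighted manifold with $w=1$ and $\Lambda=0$. For a positive rational $t$, let $t\bA=(A,tw,\Lambda)$.

\begin{definition}
Let $B$ be an admissible submanifold of the interior of $A$ such that $X=\overline{A-B}$ is a graph manifold. The \textit{restriction} of $\bA$ to $B$ is $\bB=(B,w|_B,\Lambda_B)$, where
$$\Lambda_B=\{\,b\in H_1(\partial B)\mid b \text{ is homologous in } X \text{ to an element of }\Lambda\,\}.$$
\end{definition}

Removing a boundary collar does not change the isomorphism class. We will do this without comment when a submanifold meets $\partial A$.

\begin{lem}\label{lem:Trans}
A restriction is a weighted manifold. If $\bB$ is a restriction of $\bA$ and $\bC$ is a restriction of $\bB$, then $\bC$ is a restriction of $\bA$.
\end{lem}

\begin{proof}
Suppose that $b,b'$ are homologous in $X$ to $\lambda,\lambda'\in\Lambda$. On each component of $X$ the weight is constant, and the classes on the boundary which vanish in that component form an isotropic subspace. Since $\partial X=\partial A\sqcup-\partial B$, we get $\omega(b,b')=\omega(\lambda,\lambda')=0$.

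Let $X'=\overline{B-C}$. Then $X\cup X'$ is a graph manifold by (V1). By the Mayer--Vietoris sequence, $c\in H_1(\partial C)$ is homologous to $\lambda$ in $X\cup X'$ if and only if some $b\in H_1(\partial B)$ is homologous to $c$ in $X'$ and to $\lambda$ in $X$. So the two subspaces induced on $\partial C$ agree.
\end{proof}

Two examples will be used repeatedly.

\textit{Splitting.} A splitting $A_1$ of $A$ has the same boundary tori as $A$, so it inherits $w$ and $\Lambda$. The manifold obtained by cutting along the spheres, without capping, is a restriction of both $\bA$ and $\bA_1$, again with the same $\Lambda$. By Lemma \ref{lem:Trans}, $\bA$ and $\bA_1$ induce the same structure on any restriction of the cut manifold.

\textit{Filling.} Call a boundary torus $T$ \textit{fillable} if $\Lambda\cap H_1(T)\neq0$. By isotropy this intersection is a line, spanned by a slope $\alpha_T$, and the $T$-component of every element of $\Lambda$ is a multiple of $\alpha_T$. Let $A'$ be obtained by Dehn filling some of the fillable tori along these slopes, and put $\Lambda'=\Lambda\cap H_1(\partial A')$. Then
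\begin{equation}\label{eq:Fill}
\Lambda=\Lambda'\oplus\bigoplus_{T\text{ filled}}\Q\,\alpha_T .
\end{equation}
It follows that $\bA$ is a restriction of $\bA'=(A',w,\Lambda')$, and that $\Lambda'$ is the only subspace of $H_1(\partial A')$ which restricts to $\Lambda$.

\subsection{Quotients}

Let a finite group $G$ act on $\bA$ by isomorphisms. We do not assume that the action is effective, either on $A$ or on its components. The quotient $A/G$ is admissible. Let $d$ be the degree of $\pi:A\to A/G$, a locally constant function on $A/G$.

For an invariant subpolyhedron $W\subset A$, the map $\pi_*:H_1(W)^G\to H_1(W/G)$ is an isomorphism. The \textit{transfer} $\tau:H_1(W/G)\to H_1(W)^G$ is its inverse, multiplied on each component by $d$. It commutes with inclusions. We define
$$\bA/G=(A/G,\;dw,\;\tau^{-1}(\Lambda)).$$
For classes $x,y$ on a boundary torus of $A/G$ we have $\tau x\cdot\tau y=d\,(x\cdot y)$. Thus $\tau$ preserves the weighted forms, and $\bA/G$ is a weighted manifold.

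\begin{lem}\label{lem:Quot}
\begin{enumerate}
\item If $K$ is normal in $G$, then $\bA/G=(\bA/K)/(G/K)$.
\item If $\bB$ is a $G$-invariant restriction of $\bA$, then $\bB/G$ is a restriction of $\bA/G$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), degrees multiply and transfers compose.

For (2), $X/G$ is a graph manifold by (V2), and the weights agree. Let $b\in H_1(\partial B/G)$. Since $\tau$ is an isomorphism onto the invariant classes, $b$ is homologous in $X/G$ to an element of $\tau^{-1}(\Lambda)$ if and only if $\tau b$ is homologous in $X$ to an invariant element of $\Lambda$. By averaging over $G$, this holds if and only if $\tau b\in\Lambda_B$.
\end{proof}

\section{Covering invariants}\label{sec:Invariants}

\subsection{The core}

Given $\bA$, take a complete splitting and restrict to the union of its hyperbolic pieces. The result $h(\bA)$ is well-defined up to isomorphism, and it is unchanged if we first split $\bA$.

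\begin{definition}
If $h(\bA)$ has no fillable torus, the \textit{core} of $\bA$ is $c(\bA)=h(\bA)$. Otherwise $c(\bA)$ is the core of the weighted manifold obtained by filling all the fillable tori of $h(\bA)$.
\end{definition}

The recursion ends by (V3) and (V4). The core is a possibly empty union of hyperbolic manifolds with no fillable tori, and its volume is at most $\vol(A)$.

\begin{prop}\label{prop:Core}
If $\bB$ is a restriction of $\bA$, then $c(\bA)\cong c(\bB)$.
\end{prop}

\begin{proof}
We induct on $\vol(B)$. Let $\bH=h(\bB)$, so that $c(\bB)=c(\bH)$ and $\vol(H)=\vol(B)$. Choose the tori of the decomposition disjoint from the capping balls, and let $H^\circ$ be $H$ with those balls removed. By Lemma \ref{lem:Trans} and the remarks on splitting, $\bH^\circ$ is a restriction of $\bB$, and hence of $\bA$, with the same subspace as $\bH$.

Split $A$ along the boundary spheres of $H^\circ$ and along spheres which completely split $\overline{A-H^\circ}$. We obtain $\bA_1$ with $c(\bA_1)=c(\bA)$ and
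$$A_1=H\cup X_1,$$
where $X_1$ is a graph manifold with irreducible components. The restriction of $\bA_1$ to $H$ is $\bH$. There are two cases.

Suppose that no component of $X_1$ adjacent to $H$ is a solid torus. An irreducible manifold with a compressible boundary torus is a solid torus, so $\partial H$ is incompressible on both sides and $A_1$ is irreducible. The components of $X_1$ adjacent to $H$ decompose along incompressible tori into Seifert fibered pieces. By uniqueness of the torus decomposition, $H$ is the union of the hyperbolic pieces of $A_1$. Thus $h(\bA_1)=\bH$, and we are done.

Now suppose that a solid torus component $V$ of $X_1$ is attached to $T\subset\partial H$. Its meridian lies in $\Lambda_H$, so $T$ is fillable. Let $\bH'$ be the restriction of $\bA_1$ to $H\cup V$. By (V3) we have $\vol(H')<\vol(B)$, so $c(\bA_1)\cong c(\bH')$ by induction.

Let $\bH''$ be obtained by filling all the fillable tori of $\bH$, so that $c(\bH)=c(\bH'')$ by definition. The restriction of $\bH''$ to $H\cup V$ restricts further to $\bH$. By the uniqueness noted after \eqref{eq:Fill}, it is therefore $\bH'$. A second use of the induction hypothesis gives $c(\bH'')\cong c(\bH')$. Hence $c(\bA)\cong c(\bB)$.
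\end{proof}

Next we carry a group action through the construction of the core.

\begin{prop}\label{prop:Equiv}
If a finite group $G$ acts on $\bA$, then $G$ acts by isometries on $c(\bA)$ in such a way that
$$c(\bA/G)\cong c\big(c(\bA)/G\big).$$
\end{prop}

\begin{proof}
The core is reached from $\bA$ by finitely many operations of four kinds: cutting along spheres, capping spheres, restricting to the hyperbolic pieces, and filling all fillable tori. By (E1) the first three can be done equivariantly.

The fourth can also be done equivariantly. The set of fillable tori, with their slopes, is invariant because $\Lambda$ is. The stabilizer of a torus $T$ acts affinely for a suitable flat structure, so it preserves the foliation by straight circles of slope $\alpha_T$. Coning off these circles extends the action over the solid torus.

At each step, one of the two weighted manifolds is an invariant restriction of the other. By Lemma \ref{lem:Quot}(2) and Proposition \ref{prop:Core}, their quotients have isomorphic cores. Finally, (E2) makes the action on $c(\bA)$ isometric.
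\end{proof}

\subsection{The root}

Fix a prime $p$. For a core $\bC$, let $\Aut(\bC)$ be the finite group of isometries which preserve orientation, weights and $\Lambda$. By Mostow--Prasad rigidity, isomorphic cores are isomorphic by an isometry. If $G\subset\Aut(\bC)$ is non-trivial, then $C\to C/G$ has degree at least $2$ over some component, so (V2) gives
\begin{equation}\label{eq:Drop}
\vol(C/G)<\vol(C).
\end{equation}

\begin{definition}
Let $\bC=c(\bA)$, and let $S$ be a Sylow $p$-subgroup of $\Aut(\bC)$. The \textit{$p$-root} of $\bA$ is $r_p(\bA)=\bC$ if $S$ is trivial, and $r_p(\bA)=r_p(\bC/S)$ otherwise.
\end{definition}

The recursion ends by \eqref{eq:Drop} and (V4). Sylow subgroups are conjugate, so the root is well-defined up to isomorphism. It depends only on the core, and $r_p(t\bA)=t\,r_p(\bA)$.

\begin{thm}\label{thm:Root}
If a finite $p$-group $G$ acts on $\bA$, then $r_p(\bA/G)\cong r_p(\bA)$.
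\end{thm}

\begin{proof}
We induct on $\vol(A)$. Let $\bC=c(\bA)$. By Proposition \ref{prop:Equiv} we have $r_p(\bA/G)\cong r_p(\bC/G)$, and we may replace $G$ by its image in $\Aut(\bC)$. If the image is trivial, there is nothing more to prove.

Otherwise $G$ lies in a Sylow $p$-subgroup $S$. Every subgroup of a finite $p$-group is subnormal, so there is a chain
$$G=G_0\lhd G_1\lhd\cdots\lhd G_k=S.$$
By \eqref{eq:Drop}, each $C/G_i$ has volume less than $\vol(A)$. The induction hypothesis applies to the action of $G_{i+1}/G_i$ on $\bC/G_i$, and with Lemma \ref{lem:Quot}(1) it gives $r_p(\bC/G_i)\cong r_p(\bC/G_{i+1})$. Therefore $r_p(\bC/G)\cong r_p(\bC/S)=r_p(\bA)$.
\end{proof}

In Example \ref{ex:Klein}, take $A$ and $A(\alpha)$ hyperbolic. The union of $A$ with the $I$-bundle has hyperbolic part $A$, with $\Lambda=\Q\alpha$. Its core is therefore $A(\alpha)$, in agreement with the theorem.

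\section{Proofs of the theorems}\label{sec:Proofs}

We first prove Theorem \ref{thm:Two}. The method is to do surgery in the base of a branched covering, along curves with trivial monodromy, so that the base is unchanged while the covering manifold changes. For double coverings this is a variant of the Montesinos trick \cite{Mo1}. Surgery in the kernel of a dihedral coloring, and its lift to the covering, are studied in \cite{Mos,KM}.

\subsection{Claspers}

A \textit{tree clasper} of degree $j$ is an embedded surface modeled on a unitrivalent tree. It has $j$ disks called \textit{nodes} and $j+2$ annuli called \textit{leaves}, joined by bands called \textit{edges}. It determines a framed link in its regular neighborhood. Surgery along this link preserves homology, and surgeries of degree $j$ generate \textit{$Y_j$-equivalence}. We use the following facts \cite{Ha,GGP}; see \cite{Mas} for a survey.

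\begin{enumerate}
\item[(C1)] Every homology sphere is $Y_1$-equivalent to $S^3$ \cite{Mat}. A manifold $Y_j$-equivalent to $S^3$ is the surgery $S^3_C$ along a disjoint union $C$ of tree claspers of degree $j$.
\item[(C2)] If a leaf is the collar of a disk which otherwise misses $C$, then the tree containing that leaf may be deleted without changing the surgered manifold.
\item[(C3)] The manifolds $Y_j$-equivalent to $S^3$, taken up to $Y_{j+1}$-equivalence, form an abelian group $\mathcal{G}_j$ under connected sum. The class of $S^3_C$ is the sum of the classes of the trees in $C$. The class of a tree is additive under writing a leaf as a band sum.
\end{enumerate}

A crossing change on a leaf is a band sum with an unknot. So (C3) implies that every element of $\mathcal{G}_j$ is a sum of classes of trees which have an unknotted leaf.

\subsection{Double coverings}

\begin{prop}\label{prop:Double}
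If $M$ is $Y_j$-equivalent to $S^3$, then $M$ has a double branched covering which is $Y_{j+1}$-equivalent to $S^3$.
\end{prop}

\begin{proof}
Let $C\subset S^3$ be a tree of degree $j$ with an unknotted leaf of framing $n$. Let $\iota$ be a rotation of order $2$, and take a round $\iota$-invariant circle meeting the axis twice. Thicken it to an invariant annulus $E$, perpendicular to the axis at both points, with $n$ half twists on each of its two halves. Then $\iota$ exchanges the boundary circles of $E$, and $E/\iota$ is a disk.

Isotope $C$ so that the given leaf is a collar of one boundary circle of $E$, and the rest of $C$ misses $E$. By general position we may assume that $C$ misses the axis and $\iota C$. The image of $C$ in $S^3/\iota=S^3$ has a leaf which is a collar of $E/\iota$, so surgery on it gives $S^3$ by (C2). Hence $S^3_{C\cup\iota C}$ is a double covering of $S^3$ branched over a knot.The trees $C$ and $\iota C$ are isotopic, so this covering represents $2[C]\in\mathcal{G}_j$. Taking connected sums of the branch knots, we find a double branched covering $J$ of $S^3$ which represents $-2[M]$. Place its branch knot in a ball in $M$. The resulting double covering of $M$ is $M\#M\#J$, which represents $0$.
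\end{proof}

In particular, every $2$-equivalence class of homology spheres contains manifolds which are $Y_j$-equivalent to $S^3$ for arbitrarily large $j$.

\subsection{Dihedral coverings}

Let $q$ be an odd prime. The dihedral group of order $2q$ acts on $\Z_q$, and each reflection fixes exactly one point. An \textit{irregular dihedral covering} is a $q$-fold branched covering with this monodromy group, in which every meridian acts by a reflection. Passing through the Galois closure, as in the introduction, shows that its total space is $\{2,q\}$-equivalent to its base.

\begin{prop}\label{prop:Deep}
If $M$ is $Y_q$-equivalent to $S^3$, then $M$ is an irregular dihedral $q$-fold covering of $S^3$.
\end{prop}

\begin{proof}
Let $L$ be the two-component unlink, with meridians acting by $x\mapsto-x$ and $x\mapsto1-x$, and let $f:Z\to S^3$ be the corresponding covering. A sphere separating the components of $L$ lifts to $q$ spheres. They cut $Z$ into a linear chain of copies of $S^2\times I$, with a ball at each end. So $Z=S^3$, and by (C1) we may write $M=Z_C$, where $C$ is a union of trees with $q+2$ leaves each.

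\textit{Step 1: A clasper in the base.} Let $\Delta$ be a small disk which meets a short arc of $L$ twice, with $\partial\Delta$ null-homotopic in $S^3-L$. Then $f^{-1}(\Delta)$ consists of one disk, which maps homeomorphically, and $(q-1)/2$ annuli, each of which double covers $\Delta$.

We embed a copy $\overline{C}$ of the abstract clasper $C$ in $S^3-L$. In each tree, $q-1$ of the leaves will be collars of disjoint disks of the above kind. The remaining leaves will be small loops. Each tree has trivial monodromy, and so has $q$ lifts. Choose one of them, the \textit{principal lift}, and match the other $q-1$ lifts with the $q-1$ special leaves. Since the monodromy is transitive, we can route the edge to each special leaf so that the matching lift ends on the disk component of $f^{-1}(\Delta)$. The principal lift then ends on an annulus component. We keep the interiors of the disks $\Delta$ disjoint from $\overline{C}$.

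By (C2), surgery on $\overline{C}$ gives $S^3$. The covering extends over the surgery because the monodromy is trivial. By (C2) again, all the non-principal lifts may be deleted. So surgery on the union of the principal lifts is an irregular dihedral covering of $S^3$. It remains to make this union isotopic to $C$.

\textit{Step 2: Crossing changes.} Regard each $\Delta$ as a thin band along an arc joining its two points on $L$. The union of $\overline{C}$ with these bands is a thickening of a graph $K$. Upstairs, enlarge each special leaf of a principal lift to the whole annulus of $f^{-1}(\Delta)$ which contains it. This does not change the isotopy class of the principal lifts. We obtain a clasper $F$ with a spine $\Gamma$, and $f:\Gamma\to K$ is at most two-to-one.

A crossing change of the thickened graph $K$, made in a ball disjoint from $L$, preserves all the properties used in Step 1. We claim that any single crossing change of $\Gamma$ is induced by one of this kind.

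Suppose that the desired change takes place near an arc $\delta$ joining points $u,u'\in\Gamma$. By general position, $f(\delta)$ is embedded and its interior misses $K\cup L$. We first arrange that no other lift of $f(\delta)$ has both endpoints on $\Gamma$. There is at most one such lift, since it must begin at the other point of $\Gamma$ over $f(u)$. If there is one, push a finger of $\delta$, in the complement of $\Gamma$, across a component of $f^{-1}(L)$ of branching index one. This does not affect the isotopy class of the crossing change. It alters the monodromy along $f(\delta)$ by a reflection which fixes the sheet of $\delta$, and hence moves every other sheet. The offending lift now has a different endpoint. As $\Gamma$ has at most two points over $f(u')$, one of which is $u'$, the new endpoint is not on $\Gamma$.

Now make the corresponding crossing change of $K$ in a thin ball around $f(\delta)$. This ball has $q$ lifts. In the lift around $\delta$ we get the desired crossing change. Each of the others contains at most one strand of $\Gamma$, which is only moved by an isotopy. This proves the claim. Since $Z$ is simply connected, finitely many such changes make $\Gamma$ isotopic to the spine of $C$.

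\textit{Step 3: Framings.} The surfaces $F$ and $C$ now thicken the same trivalent graph. So they differ by half twists in the edges and full twists in the leaves. Twists in an edge or in an ordinary leaf of $F$ can be inserted directly in $\overline{C}$. A half twist in a band $\Delta$ lifts to two half twists of the same sign in the corresponding leaf of $F$, and so gives a full twist. These changes also preserve the properties used in Step 1. After making them, $F$ is isotopic to $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Two}]
By (C1) and $q-1$ applications of Proposition \ref{prop:Double}, every homology sphere is $2$-equivalent to a manifold which is $Y_q$-equivalent to $S^3$. By Proposition \ref{prop:Deep}, that manifold is $\{2,q\}$-equivalent to $S^3$.
\end{proof}

\subsection{Main result}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Let $N\to M$ be a $p$-fold cyclic branched covering. As a weighted manifold, $N/\Z_p$ is $M$ with weight $p$. Theorem \ref{thm:Root} therefore gives
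\begin{equation}\label{eq:Scale}
r_p(N)\cong p\,r_p(M).
\end{equation}
So the oriented manifold underlying $r_p(M)$ is an invariant of $p$-equivalence.

The root of $S^3$ is empty. If $M\in\mathcal{H}_p$, then $M$ is its own core and $\Aut(M)$ has order prime to $p$, so $r_p(M)=M$. This proves (1).

For (3), define
$$v_p(M)=\sum_R w(R)\vol(R),$$
where $R$ runs over the components of $r_p(M)$. This is the hyperbolic volume for $M\in\mathcal{H}_p$, and \eqref{eq:Scale} gives $v_p(N)=p\,v_p(M)$.

For (2), take a hyperbolic knot whose complement has no non-trivial isometries, such as $9_{32}$ \cite{HW}. For large $n$, its $1/n$ surgery $M_n$ is a hyperbolic homology sphere in which the core of the filling is the unique shortest geodesic. An isometry of $M_n$ preserves this geodesic, and so is trivial by Mostow--Prasad rigidity for the complement (compare \cite{Ko}). Thus $M_n\in\mathcal{H}_p$ for every $p$. The volumes of the $M_n$ converge strictly from below to that of the complement, so they take infinitely many values. By (1), the $M_n$ lie in infinitely many $p$-equivalence classes.
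\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Primes}]
By Theorem \ref{thm:Main}, $P$ has at least two elements. If $N\to M$ is a $p$-fold cyclic branched covering, then $H_1(N;\Q)$ is the direct sum of $H_1(M;\Q)$ and a vector space over $\Q(e^{2\pi i/p})$. For odd $p$, the first Betti numbers of $N$ and $M$ therefore have the same parity. So if $2\notin P$, then $S^1\times S^2$ is not $P$-equivalent to $S^3$.
\end{proof}

\end{document}
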